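# A short uniform proof that cuspidal local systems are clean

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group in any characteristic. We give a short proof that every cuspidal local system on $G$ is clean and that its intersection complex is a character sheaf. The proof uses no classification and no case analysis. Its main step combines Artin's vanishing theorem with localization in equivariant cohomology.

## 1. Introduction

Let $G$ be a connected reductive group over an algebraically closed field $k$ of characteristic $p\ge 0$. Sheaves have coefficients in $\Lambda=\overline{\mathbb Q}_\ell$, where $\ell\ne p$. For a local system $\mathcal E$ on a smooth irreducible subvariety $j:\Sigma\hookrightarrow G$, put $\mathrm{IC}(\Sigma,\mathcal E)=j_{!*}(\mathcal E[\dim\Sigma])$.

**Theorem.** *Let $(\Sigma,\mathcal E)$ be a cuspidal pair for $G$ in the sense of Lusztig* [L2]. *Then:*

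*(a) $\mathrm{IC}(\Sigma,\mathcal E)$ is a character sheaf;*

*(b) $\mathcal E$ is clean, that is, $\mathrm{IC}(\Sigma,\mathcal E)=j_!\mathcal E[\dim\Sigma]$.*

As noted in [Os, 1.2], part (a) and [L3, 7.1] imply that character sheaves are the same as admissible complexes.

### Previous proofs

The theorem is known. Its proof was assembled in three stages.

- Lusztig [L3] proved it for classical groups, and for exceptional groups outside some small characteristics. His proof goes type by type and is interwoven with the classification of character sheaves. Shoji [Sh] obtained further results in bad characteristic by Shintani descent.
- Ostrik [Os] proved (a) in general, and (b) apart from one local system in each of the types $F_4$ and $E_8$ for $p=2$. He separates cuspidal local systems by the eigenvalue of a canonical automorphism, computed from Spaltenstein's tables. His proof builds on [L3] and [Sh], and obtains (a) by comparing two classifications.
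- Lusztig [L5] settled the last two cases. His argument uses the earlier results and relies in part on computer calculations.

The 2026 survey [L6, §5] still refers to [L3] and [L5] for the equivalence of the two definitions of character sheaves. I know of no earlier proof of the theorem that avoids classification.

### What is new

The contribution is the proof. It treats all groups and characteristics at once, including the two cases excluded in [Os]. It uses no classification, no generalized Springer correspondence, no decomposition theorem, and nothing about character sheaves beyond their definition.

The new step is a degree count. Let $A$ be cuspidal, let $K$ be an equivariant perverse sheaf, and put $V=R\Gamma_c(G,A\otimes K)$.

1. Since $G$ is affine, $V$ lives in degrees $[-\dim G,0]$.
2. Since $A$ is cuspidal, localization shows that the equivariant cohomology of $V$ is finite-dimensional.
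3. For a nonzero complex with this property, the top and bottom degrees differ by at least $\dim G$.

So $V\neq0$ forces $H^0(V)=\operatorname{Hom}(K,\mathbb DA)^*\ne0$. Both parts of the theorem follow by choosing $K$ suitably. The supporting arguments adapt known ideas, which are credited where they occur.

## 2. Definitions and quoted results

Functors are derived, Tate twists are ignored, and $\mathbb D$ is Verdier duality. We use the standard formalism of perverse sheaves and equivariant derived categories [BBD, BL].

Let $Z$ be the connected centre of $G$, and put
$$J=Z\times G/Z .$$
This is a connected reductive group with $\dim J=\dim G$. For each $n\geq1$ invertible in $k$, it acts on $G$ by $(z,h)\cdot g=z^nhgh^{-1}$. An *orbit* means a $J$-orbit, that is, $Z$ times a conjugacy class.

A perverse sheaf or local system is called *equivariant* if it is $J$-equivariant for some $n$. For finitely many such objects we can, and always do, use a common $n$. An equivariant local system on an orbit has finite monodromy, since it comes from a representation of the component group of a stabilizer. If $G$ is semisimple, $J$ is just $G$ acting by conjugation.

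Let $P=LU_P$ be a parabolic subgroup with Levi factor $L$ and projection $\pi:P\to L$. Put
$$\operatorname{res}_PK=\pi_!(K|_P).$$
Its stalk at $l\in L$ is $R\Gamma_c(lU_P,K)$. Write $c_l$ for the $L$-conjugacy class of $l$, and put $d(l)=\dim(Zc_l)=\dim Z+\dim c_l$.

A *cuspidal pair* [L2, 2.4] consists of an orbit $\Sigma$ and an irreducible equivariant local system $\mathcal E$ on it such that
$$H_c^{\dim\Sigma-d(l)}(\Sigma\cap lU_P,\mathcal E)=0\qquad\text{for all }P\ne G\text{ and }l\in L.\tag{1}$$
A simple equivariant perverse sheaf $A$ is *strongly cuspidal* if $\operatorname{res}_PA=0$ for all $P\ne G$.

We quote five general results. The last two are needed only for part (a).

**(Q1) Artin vanishing** [BBD, 4.1.2]. If $f$ is an affine morphism and $K$ is perverse, then $f_!K\in{}^pD^{\ge0}$.

**(Q2) Braden's theorem** [Br, Ri]. Let $P,P^-$ be opposite parabolic subgroups and let $K$ be an equivariant perverse sheaf. Then
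$$\mathbb D\operatorname{res}_PK\cong\operatorname{res}_{P^-}\mathbb DK.$$
This is hyperbolic localization for conjugation by a cocharacter whose fixed, attracting and repelling sets are $L$, $P$ and $P^-$. In particular, $\mathbb D$ preserves strong cuspidality.

**(Q3) Conjugacy classes.** A connected reductive group has finitely many unipotent classes [L1]. For a conjugacy class $C\subset G$ and $l\in L$, one has $2\dim(C\cap lU_P)\le\dim C-\dim c_l$ [L2, 1.2(a)].

**(Q4) Euler characteristics on $\mathbb G_m$.** A simple perverse sheaf $M$ on $\mathbb G_m$ has $\chi_c(\mathbb G_m,M)\ge0$. Equality holds only if $M=\mathcal M[1]$ for a local system $\mathcal M$ that is tame at $0$ and $\infty$. This is immediate from the Grothendieck–Ogg–Shafarevich formula; see [Ka, §8.5].

**(Q5) Grothendieck's local monodromy theorem** [Il, §1]. For a morphism $f$ from a variety to $\mathbb G_m$, the local monodromy of $R^if_!\Lambda$ at $0$ is quasi-unipotent.

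## 3. Cuspidal implies strongly cuspidal

The dimension count below is Lusztig's; compare [L4, 23.2]. The use of Braden's theorem follows [BY].

**Lemma 1.** *If $(\Sigma,\mathcal E)$ is a cuspidal pair, then $A=\mathrm{IC}(\Sigma,\mathcal E)$ is strongly cuspidal.*

*Proof.* Fix $P\ne G$. The semisimple parts of the elements of $\overline\Sigma$ are all conjugate modulo $Z$. By the finiteness in (Q3), $\overline\Sigma$ is a finite union of orbits, and $\overline\Sigma\cap L$ is a finite union of sets $Zc_l$. The complex $\operatorname{res}_PA$ is supported on $\overline\Sigma\cap L$, because conjugation by a cocharacter contracts $lU_P$ to $l$.

Let $O\subset\overline\Sigma$ be an orbit. It meets the coset $l[G,G]\supset lU_P$ in finitely many conjugacy classes, each of dimension $\dim O-\dim Z$. So (Q3) gives
$$2\dim(O\cap lU_P)\le\dim O-d(l).$$
The complex $A|_O$ lies in degrees $\le-\dim O$, and in degrees $<-\dim O$ if $O\ne\Sigma$. Hence $H^i_c(O\cap lU_P,A)=0$ for $i>-d(l)$, and also for $i=-d(l)$ if $O\neq\Sigma$. In the remaining case $i=-d(l)$, $O=\Sigma$, it vanishes by (1).

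Thus $\mathcal H^i(\operatorname{res}_PA)$ is supported on finitely many sets $Zc_l$ of dimension $<-i$. This says that $\operatorname{res}_PA\in{}^pD^{\le-1}$.

The same count without (1), applied to $\mathbb DA=\mathrm{IC}(\Sigma,\mathcal E^\vee)$, gives $\operatorname{res}_{P^-}\mathbb DA\in{}^pD^{\le0}$. By (Q2), $\operatorname{res}_PA\in{}^pD^{\ge0}$. Therefore $\operatorname{res}_PA=0$. ∎

## 4. Orthogonality and cleanness

Fix a maximal torus $T\subset G$, and let $S=Z\times T/Z$ be the corresponding maximal torus of $J$. For $V\in D^b_J(\mathrm{pt})$, write $H^*(V)$ for its ordinary cohomology, and $H^*_J(V)$, $H^*_S(V)$ for its equivariant cohomology.

The ring $R=H^*_S(\mathrm{pt})$ is the ring of polynomial functions on $\mathfrak s=X_*(S)\otimes\Lambda$. Here a character of $S$ is identified with its first Chern class. For an $S$-variety $X$ and $F\in D^b_S(X)$, put
$$H^*_{S,c}(X,F)=H^*_S(R\Gamma_c(X,F)).$$
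This is a finitely generated $R$-module, since $R\Gamma_c(X,F)$ is built from finitely many shifted constant sheaves on the classifying stack $BS$.

For $\xi\in\mathfrak s$, let $S_\xi\subset S$ be the common kernel of the characters $\chi$ with $\chi(\xi)=0$. These characters form a saturated sublattice. So $S_\xi$ is a torus, and it is nontrivial if $\xi\ne0$. Write $X^\xi$ for its fixed set in $X$. A subscript $\xi$ on an $R$-module denotes localization at the maximal ideal of $\xi$.

The next lemma is the classical localization theorem (see [GKM, §6]), in a case where its proof is very short.

**Lemma 2.** *If $X$ is affine, restriction gives an isomorphism $H^*_{S,c}(X,F)_\xi\cong H^*_{S,c}(X^\xi,F)_\xi$.*

*Proof.* The set $X^\xi$ is the common zero set of finitely many $S$-eigenfunctions $f_1,\dots,f_r$ whose weights satisfy $\chi_i(\xi)\ne0$. Its complement is stratified by the sets
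$$X_i=\{f_1=\dots=f_{i-1}=0,\ f_i\ne0\}.$$
On $X_i$, the function $f_i$ trivializes the equivariant line bundle attached to $\chi_i$. So $\chi_i$ annihilates $H^*_{S,c}(X_i,F)$. Since $\chi_i$ is a unit at $\xi$, this module vanishes after localization. The long exact sequences of the stratification give the result. ∎

The following lemma is an algebraic form of a familiar fact: if a compact connected Lie group acts almost freely on a finite complex, the complex has cohomology in some degree at least the dimension of the group.

**Lemma 3.** *Let $0\ne V\in D^b_J(\mathrm{pt})$, and let $a$ be the lowest degree with $H^a(V)\ne0$. If $H^*_S(V)$ is finite-dimensional, then $H^i(V)\ne0$ for some $i\ge a+\dim J$.*

*Proof.* Leray–Hirsch for $BS\to BJ$ gives $H^*_S(V)\cong H^*_J(V)\otimes H^*(J/S)$. So $H^*_J(V)$ is finite-dimensional. Since $J$ is connected, the cohomology sheaves of $V$ on $BJ$ are constant, and $H^a_J(V)=H^a(V)\ne0$. Thus $H^*_J(V)$ has a top degree $b\ge a$.

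The top degree of $H^*(J)$ is $\dim J$. Indeed, $J$ is an affine space bundle over an $S$-torsor over its flag variety. If that flag variety has dimension $N$, the top degree is $2N+\dim S=\dim J$.

Let $q:\mathrm{pt}\to BJ$ be the universal torsor. We have $q_*q^*V=V\otimes q_*\Lambda$, and the cohomology sheaves of $q_*\Lambda$ are constant with stalks $H^s(J)$. Filtering $q_*\Lambda$ by its truncations gives a spectral sequence
$$E_2^{r,s}=H^r_J(V)\otimes H^s(J)\ \Longrightarrow\ H^{r+s}(V).$$
The nonzero corner term $E_2^{b,\dim J}$ survives. Hence $H^{b+\dim J}(V)\ne0$. ∎

**Proposition 4 (orthogonality).** *Let $A$ be strongly cuspidal and let $K$ be a simple equivariant perverse sheaf on $G$. If $H^*_c(G,A\otimes K)\ne0$, then $K\cong\mathbb DA$.*

*Proof.* Put $V=R\Gamma_c(G,A\otimes K)\in D^b_J(\mathrm{pt})$.

*Step 1: $H^i(V)=0$ for $i<-\dim G$.* The morphism $m:G\times G\to G$, $m(x,y)=xy^{-1}$, is affine. By (Q1),
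$$m_!(A\boxtimes K)\in{}^pD^{\ge0}(G)\subset D^{\ge-\dim G}(G).$$
The stalk of this complex at $1$ is $V$.

*Step 2: $H^*_S(V)$ is finite-dimensional.* This $R$-module is finitely generated. So it suffices to show that its localization at every $\xi\ne0$ vanishes.

If $S_\xi$ projects nontrivially to $Z$, it acts on $G/[G,G]$ through a nontrivial group of translations. Then $G^\xi$ is empty, and Lemma 2 gives the vanishing.

Otherwise $S_\xi$ is a nontrivial subtorus of $T/Z$ acting by conjugation. Then $G^\xi=L$ is a Levi factor of a parabolic subgroup $P\ne G$. Both $L$ and $P$ are $S$-stable, $\pi:P\to L$ is $S$-equivariant, and $P^\xi=L$. Apply Lemma 2 to $G$, then to $P$, and then use the projection formula:
$$
\begin{aligned}
H^*_{S,c}(G,A\otimes K)_\xi
&\cong H^*_{S,c}(L,\ A|_L\otimes K|_L)_\xi\\
&\cong H^*_{S,c}(P,\ A|_P\otimes\pi^*(K|_L))_\xi\\
&\cong H^*_{S,c}(L,\ \operatorname{res}_PA\otimes K|_L)_\xi=0 .
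\end{aligned}
$$

*Step 3.* Since $\dim J=\dim G$, Steps 1 and 2 and Lemma 3 give $H^i(V)\ne0$ for some $i\ge0$. By Verdier duality,
$$H^i(V)^*=\operatorname{Hom}(K,\mathbb DA[-i]).$$
Perverse sheaves have no negative Ext groups, so $i=0$ and $\operatorname{Hom}(K,\mathbb DA)\ne0$. Both objects are simple, so they are isomorphic. ∎

We deduce cleanness by a minimal-orbit argument, as in [L3, 7.9] and [L5, 1.5].

**Corollary 5.** *Every strongly cuspidal $A$ has the form $\mathrm{IC}(O,\mathcal F)$ for an orbit $O$ and an equivariant local system $\mathcal F$, and vanishes outside $O$.*

*Proof.* Among the orbits with $A|_O\ne0$, choose one of minimal dimension $d$. Then $A$ vanishes on $\overline O\setminus O$. Let $e$ be maximal with $\mathcal H^e(A)|_O\ne0$, and let $\mathcal F$ be an irreducible quotient of this equivariant local system.

Put $K=\mathrm{IC}(O,\mathcal F^\vee)$. Then $A\otimes K$ vanishes outside $O$, so
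$$H_c^{e+d}(G,A\otimes K)=H_c^{2d}(O,\mathcal H^e(A)\otimes\mathcal F^\vee).$$
This group surjects onto $H_c^{2d}(O,\Lambda)\ne0$. By Proposition 4, $A\cong\mathbb DK=\mathrm{IC}(O,\mathcal F)$. We already know that $A$ vanishes on $\overline O\setminus O$. ∎

**Lemma 1 and Corollary 5 prove part (b) of the theorem.**

## 5. Cuspidal sheaves are character sheaves

We recall the definition from [L3, §2]. A *Kummer* local system on a torus is a rank one local system whose order is finite and invertible in $k$. Such a local system $\mathcal L$ is multiplicative: its pullback under multiplication is $\mathcal L\boxtimes\mathcal L$.

Fix a Borel subgroup $B=TU$. For $w$ in the Weyl group $W$, with representative $\dot w$, define
$$\tau:B\dot wB\to T,\qquad \tau(u\dot wtu')=t\quad(u,u'\in U),$$
$$Y_w=\{(g,hB)\in G\times G/B:\ h^{-1}gh\in B\dot wB\}\cong G\times^B B\dot wB .$$
Let $\mathcal L$ be a $w$-invariant Kummer local system on $T$. Then $\tau^*\mathcal L$ is equivariant for conjugation by $B$, so it defines a $G$-equivariant local system $\widetilde{\mathcal L}$ on $Y_w$. Put $K_w^{\mathcal L}=(\mathrm{pr}_1)_!\widetilde{\mathcal L}$.

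The *character sheaves* are the simple constituents of the perverse cohomology sheaves of the complexes $K_w^{\mathcal L}$. They are equivariant in the sense of §2: take $n$ to be the order of $\mathcal L$.

By Proposition 4, we need only find some $K_w^{\mathcal L}$ that pairs nontrivially with a given strongly cuspidal sheaf. The next lemma supplies $\mathcal L$. It is a variant of the conservativity of the Mellin transform [GL].

**Lemma 6.** *Let $f:X\to Q$ be a morphism from a variety to a torus, and let $\mathcal F$ be a local system on $X$ with finite monodromy. If $f_!\mathcal F\ne0$, then $H^*_c(X,\mathcal F\otimes f^*\mathcal L)\ne0$ for some Kummer local system $\mathcal L$ on $Q$.*

*Proof.* The case $\dim Q=0$ is trivial. Suppose $Q=\mathbb G_m$, and let $M$ be a nonzero perverse cohomology sheaf of $f_!\mathcal F$. By (Q1), perverse sheaves on $\mathbb G_m$ have compactly supported cohomology only in degrees $0$ and $1$. So the perverse spectral sequence of $f_!\mathcal F\otimes\mathcal L$ degenerates, and it suffices to find $\mathcal L$ with $H^*_c(\mathbb G_m,M\otimes\mathcal L)\ne0$.

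If $\chi_c(\mathbb G_m,M)\ne0$, take $\mathcal L=\Lambda$. Otherwise (Q4) shows that every composition factor of $M$ has Euler characteristic zero. A simple quotient of $M$ is then $\mathcal M[1]$, with $\mathcal M$ an irreducible tame local system. The tame fundamental group of $\mathbb G_m$ equals the tame inertia group at $0$. This group is abelian, so $\mathcal M$ has rank one.

On a dense open set, $\mathcal M$ is a quotient of some $R^if_!\mathcal F$. That sheaf is a summand of $R^i(fc)_!\Lambda$ for a suitable finite étale cover $c$ of $X$. By (Q5), $\mathcal M$ has finite order, and being tame it is Kummer. Take $\mathcal L=\mathcal M^{-1}$. Then $H^1_c(\mathbb G_m,M\otimes\mathcal L)$ surjects onto $H^2_c(\mathbb G_m,\Lambda)\ne0$.

In general, write $Q=Q_1\times\mathbb G_m$ and $f=(f_1,f_2)$. Choose a point $(t_1,t_2)$ where $f_!\mathcal F$ has a nonzero stalk. The case already proved, applied to $f_2:f_1^{-1}(t_1)\to\mathbb G_m$, gives a Kummer local system $\mathcal L_2$ such that $f_{1!}(\mathcal F\otimes f_2^*\mathcal L_2)$ is nonzero at $t_1$. Now apply induction on $\dim Q$ to $f_1$ and $\mathcal F\otimes f_2^*\mathcal L_2$. ∎

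**Proposition 7.** *If $A$ is strongly cuspidal, then $\mathbb DA$ is a character sheaf.*

*Proof.*

*Step 1: $H^*_c(\dot wU,A)\ne0$ for some $\dot w\in N_G(T)$.* This is the standard nonvanishing of the horocycle transform, as in [MV]. We include the argument.

Let $\mathcal B$ be the variety of Borel subgroups, of dimension $N$. Let
$$\mu:\widetilde U=\{(u,B')\in G\times\mathcal B:\ u\in U_{B'}\}\longrightarrow G$$
be the first projection. The variety $\widetilde U$ is smooth of dimension $2N$, the map $\mu$ is proper, and $\mu^{-1}(1)=\mathcal B$. Let $\delta$ be the skyscraper sheaf at $1\in G$. The cycle class of $\mathcal B$, and restriction to $\mathcal B$ followed by the trace map, give morphisms
$$\delta[-2N]\longrightarrow\mu_!\Lambda\longrightarrow\delta[-2N].$$
Their composite is the self-intersection number of $\mathcal B$. The Chern roots of the normal bundle $G\times^B\operatorname{Lie}U$ are opposite to those of the tangent bundle, so this number is $(-1)^N|W|\ne0$. Hence $\delta[-2N]$ is a direct summand of $\mu_!\Lambda$.

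Choose $g$ with $A_g\ne0$, and let $A'$ be the pullback of $A$ under $x\mapsto gx$. Then $A_g[-2N]$ is a summand of
$$R\Gamma_c(G,A'\otimes\mu_!\Lambda)=R\Gamma_c(\widetilde U,\mu^*A').$$
Projecting $\widetilde U$ to $\mathcal B$, we find $B'$ with $H^*_c(gU_{B'},A)\ne0$. By conjugation we may assume $B'=B$. Write $g=u\dot wu'$ with $u,u'\in U$ and $\dot w\in N_G(T)$. Then $gU=u(\dot wU)u^{-1}$, which proves the claim.

*Step 2: the choice of $\mathcal L$.* By Corollary 5, $A$ is a shift of the extension by zero of a local system with finite monodromy on an orbit $O$. By Step 1, Lemma 6 applies to $\tau:O\cap\dot wB\to T$. It gives a Kummer local system $\mathcal L$ such that
$$H^*_c(\dot wB,F)\ne0,\qquad\text{where }F=A|_{\dot wB}\otimes\tau^*\mathcal L.\tag{2}$$

We check that $\mathcal L$ is $w$-invariant. Define $\phi:T\to T$ by $\phi(t)=\dot w^{-1}t\dot w\,t^{-1}$. Then $\tau(txt^{-1})=\phi(t)\tau(x)$ for $x\in\dot wB$. So the automorphism $(t,x)\mapsto(t,txt^{-1})$ of $T\times\dot wB$ pulls $\Lambda\boxtimes F$ back to $\phi^*\mathcal L\boxtimes F$. Pushing forward to $T$ shows that each local system $\phi^*\mathcal L\otimes H^i_c(\dot wB,F)$ is constant. By (2), $\phi^*\mathcal L$ is trivial, which means that $w$ fixes $\mathcal L$.

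*Step 3: conclusion.* Let $\Omega$ be the $G$-orbit of $(B,\dot wB)$ in $G/B\times G/B$, and consider the $G$-equivariant map
$$\rho:Y_w\to\Omega,\qquad(g,hB)\mapsto(hB,ghB).$$
Its fibre over $(B,\dot wB)$ is $\dot wB$, and the stabilizer $B\cap\dot wB\dot w^{-1}$ of that point is connected. So the cohomology sheaves of $\rho_!(\mathrm{pr}_1^*A\otimes\widetilde{\mathcal L})$, being $G$-equivariant, are constant with stalks $H^i_c(\dot wB,F)$. For the largest $i$ with nonzero stalk, which exists by (2), we get
$$H_c^{i+2\dim\Omega}(G,A\otimes K_w^{\mathcal L})
=H_c^{i+2\dim\Omega}(Y_w,\mathrm{pr}_1^*A\otimes\widetilde{\mathcal L})
\cong H^i_c(\dot wB,F)\ne0 .$$
Hence $H^*_c(G,A\otimes K)\ne0$ for some simple constituent $K$ of a perverse cohomology sheaf of $K_w^{\mathcal L}$. This $K$ is a character sheaf, and $K\cong\mathbb DA$ by Proposition 4. ∎

For a cuspidal pair $(\Sigma,\mathcal E)$, the sheaf $\mathbb D\,\mathrm{IC}(\Sigma,\mathcal E)$ is strongly cuspidal by Lemma 1 and (Q2). **Applying Proposition 7 to it proves part (a), and completes the proof of the theorem.**
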